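\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newenvironment{parts}{\begin{enumerate}[label=\textup{\textbf{\alph*)}},topsep=2pt,itemsep=0pt]}{\end{enumerate}}
\newcommand{\END}{\hfill$\vartriangleleft$}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lt}{\operatorname{lt}}

\title{Smooth unirational hypersurfaces\\ in every Fano degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

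\begin{document}
\maketitle

\begin{abstract}
We construct smooth unirational hypersurfaces of degree $d$ in $\PP^n$ for all $n\geq d\geq 3$ and over every field. In characteristic zero the bound $n\geq d$ is optimal. In particular, we obtain a smooth quintic fourfold that is unirational over $\Q$, and unirational birationally superrigid varieties in every dimension at least three. The parametrizations are explicit.
\end{abstract}

\tableofcontents

\section{Introduction}

A line that meets a hypersurface of degree $d$ with multiplicity $d-1$ at some point meets it in exactly one further point, and this point depends rationally on the line. For $d=2$ this gives the stereographic parametrization of a quadric. For higher degrees the difficulty is to find a family of such lines that is itself rational and whose residual points fill the hypersurface.

A variety $X$ over a field $k$ is \emph{unirational} if there is a dominant rational map $\PP^{\dim X}\dashrightarrow X$ defined over $k$. In characteristic zero, a smooth unirational hypersurface of degree $d$ in $\PP^n$ has no canonical forms. It is therefore \emph{Fano}, which means that $d\leq n$. We ask whether there is any other constraint on the degree.

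\begin{problem}
\label{pro:main}
For which $d\geq 3$ and $n\geq 2$ does there exist, in characteristic zero, a smooth unirational hypersurface of degree $d$ in $\PP^n$?
\end{problem}

Smooth cubics of dimension at least two with a rational point are unirational; see \cite{kol-cubic} for arbitrary fields. Smooth unirational quartic threefolds were found by Segre \cite[1960]{segre}, and Marchisio extended his construction to larger families \cite[2000]{marchisio}. Conte, Marchisio and Murre obtained smooth unirational quintics for $n\geq 7$ \cite[2008]{cmm}. See \cite{mas1,mas2} for recent accounts of the low degree cases.

For arbitrary $d$, Morin showed that a general complex hypersurface is unirational if $n$ is large enough \cite[1940]{morin}. Harris, Mazur and Pandharipande extended this to all smooth hypersurfaces \cite[1998]{hmp}, and Beheshti and Riedl proved that $n\geq 2^{d!}$ suffices \cite[2021]{br1}. For general hypersurfaces Cheng obtained a better bound, which is doubly exponential in $d$ \cite[2025]{cheng}.

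When $d$ is close to $n$, a very general hypersurface is expected not to be unirational \cite{bs,br2}. In this range even single examples were missing. To our knowledge, no smooth hypersurface of degree $n\geq 5$ in $\PP^n$ was known to be unirational in characteristic zero, and no such examples were known with $d$ arbitrary and $n$ bounded by a polynomial in $d$.

\begin{theorem}
\label{thm:exist}
For every field $k$ and all $n\geq d\geq 3$, there exists a smooth hypersurface of degree $d$ in $\PP^n$ that is unirational over $k$.
\end{theorem}

This solves Problem~\ref{pro:main}.

\begin{corollary}
\label{cor:iff}
Let $k$ be a field of characteristic zero, $d\geq 3$ and $n\geq 2$. There exists a smooth unirational hypersurface of degree $d$ in $\PP^n$ over $k$ if and only if $d\leq n$.
\end{corollary}

The hypersurfaces in Theorem~\ref{thm:exist} are taken from the following family.

\begin{theorem}
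\label{thm:family}
Let $k$ be a field, $n\geq d\geq 3$ and $\lambda_0,\ldots,\lambda_n\in k$. If $\lambda_n\neq 0$ or $(d-1)\lambda_0\neq 0$, then the hypersurface in $\PP^n$ defined by
\[
x_0x_1^{d-1}+x_1x_2^{d-1}+\cdots+x_{n-1}x_n^{d-1}+x_0^{d-1}(\lambda_0x_0+\cdots+\lambda_nx_n)=0
\]
is geometrically integral and unirational over $k$.
\end{theorem}

The family contains the \emph{chain hypersurface} $C_{d,n}$ and the \emph{Klein hypersurface} $K_{d,n}$:
\begin{align*}
C_{d,n}\colon\quad & x_0^d+x_0x_1^{d-1}+\cdots+x_{n-1}x_n^{d-1}=0,\\
K_{d,n}\colon\quad & x_nx_0^{d-1}+x_0x_1^{d-1}+\cdots+x_{n-1}x_n^{d-1}=0.
\end{align*}
Both are smooth in characteristic zero, and at least one of them is smooth in any given characteristic (see Lemma~\ref{lem:smooth}). A parametrization of the quintic fourfold $C_{5,5}$ is written out in Example~\ref{exm:quintic}.

The case $d=n$ is of special interest because of the following result. It is due to Iskovskikh and Manin for $n=4$ \cite[1971]{im} and, after work of Pukhlikov and others, to de~Fernex in general \cite[2013]{df}. See \cite{kol-rigid} for a proof and its history.

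\begin{known}
\label{thm:rigid}
A smooth complex hypersurface of degree $n\geq 4$ in $\PP^n$ is birationally superrigid: every birational map from it to a Mori fibre space is an isomorphism.
\end{known}

Segre's quartics thus became counterexamples to the L\"uroth problem. We obtain counterexamples of the same kind in all higher dimensions.

\begin{corollary}
\label{cor:rigid}
For all $n\geq 4$, the smooth hypersurfaces $C_{n,n}$ and $K_{n,n}$ are unirational over $\Q$ and birationally superrigid over $\C$. Their $\Q$-points are Zariski dense.
\end{corollary}

Hence no obstruction to unirationality can apply to all smooth hypersurfaces of degree $n$ in $\PP^n$. Our examples are special, and we make no claim about general hypersurfaces. For $n>d$ the method does give much larger families.

\begin{theorem}
\label{thm:section}
Let $d\geq 3$ and let $k$ be an infinite field in which $d-1\neq 0$. Every smooth hypersurface of degree $d$ in $\PP^N$ with $N\geq 2$ is a linear section of a smooth hypersurface of degree $d$ in $\PP^{N+d}$ that is unirational over $k$.
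\end{theorem}

Let us describe the proof of Theorem~\ref{thm:family}. We use lines that have contact of order at least $d-1$ at a point of the hyperplane $x_0=0$. Taking residual points of highly tangent lines is a classical idea, which underlies both Segre's example and Cheng's bound. Finding such a line through a given point requires solving equations of degrees $2,\ldots,d$ for its direction. We instead prescribe the direction in logarithmic coordinates and solve for the point. The $d-1$ equations are then linear in the $n$ monomials $y_i=x_{i-1}x_i^{d-1}$, so they have a nonzero solution if $n\geq d$. The use of monomials as coordinates is familiar from the work of Delsarte and Shioda \cite{shioda2}. In our case $x_0,\ldots,x_{n-1}$ are rational functions of $y_1,\ldots,y_n$ and $x_n$, so the family of lines is rational. The main step is to show that the residual points are dense. We deduce this from the leading monomials of the minors of the linear system.

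\section{Preliminaries}

Varieties and maps are defined over an arbitrary field $k$. An integral variety $X$ is unirational as soon as there is a dominant rational map $\Aff^N\dashrightarrow X$ for some $N$. This also holds if $k$ is finite (see \cite{ohm} or \cite[Lemma~2.3]{kol-cubic}). We call a form \emph{nonsingular} if the form and its partial derivatives have no common zero over $\bar k$ other than the origin.

\begin{notation}
\label{ntn:F}
We fix integers $n\geq d\geq 3$ and put $m:=d-1\geq 2$. For $\lambda_0,\ldots,\lambda_n\in k$ we write
\[
\Phi:=\sum_{i=1}^n x_{i-1}x_i^m
\qquad\text{and}\qquad
F:=\Phi+x_0^m\sum_{i=0}^n\lambda_ix_i.
\]
The derivative with respect to $x_i$ is denoted by $\partial_i$. Binomial coefficients are regarded as elements of $k$.
\END
\end{notation}

\begin{lemma}
\label{lem:smooth}
With Notation~\ref{ntn:F}, the following statements hold.
\begin{parts}
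\item The form $F$ is irreducible over $\bar k$.
\item Suppose that $m\neq 0$ in $k$. Let $G(x_0,u_1,\ldots,u_N)$ with $N\geq 0$ be a form of degree $d$. If $G(x_0,u)$ and $G(0,u)$ are nonsingular in their respective variables, then $\Phi+G$ is nonsingular. In particular, $C_{d,n}$ is smooth.
\item If $(-m)^{n+1}\neq 1$ in $k$, then $K_{d,n}$ is smooth.
\end{parts}
\end{lemma}

\begin{proof}
a) We have $F|_{x_0=0}=x_1x_2^m+(x_2x_3^m+\cdots+x_{n-1}x_n^m)$. If $n\geq 4$, then this form is linear in $x_1$ with coprime coefficients. Thus it is irreducible, and so is $F$.

If $n=3$, then its irreducible factors are $x_2$ and $x_1x_2^{m-1}+x_3^m$. A reducible $F$ would therefore have a factor $x_2-\alpha x_0$ with $\alpha\in\bar k$. This is impossible, since the monomial $x_0x_1^m$ has coefficient $1$ in $F(x_0,x_1,\alpha x_0,x_3)$.

b) Let $(x,u)$ be a common zero of $H:=\Phi+G$ and its partial derivatives, and put $y_i:=x_{i-1}x_i^m$. We have $x_n\partial_nH=my_n$ and $x_i\partial_iH=my_i+y_{i+1}$ for $1\leq i<n$. Hence $y_1=\cdots=y_n=0$, and so $G$ vanishes at $(x_0,u)$. The derivatives of $G$ with respect to $u$ also vanish there, so Euler's identity gives $x_0\partial_0G=0$.

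If $x_0\neq 0$, this contradicts the nonsingularity of $G$. Thus $x_0=0$, and then $u=0$ because $G(0,u)$ is nonsingular. The equations $\partial_0H=0,\ldots,\partial_{n-1}H=0$ now successively give $x_1=0,\ldots,x_n=0$. The last assertion is the case $N=0$ and $G=x_0^d$.

c) We read indices modulo $n+1$ and put $y_i:=x_{i-1}x_i^m$ and $H:=\sum_{i=0}^ny_i$. At a common zero of the derivatives we have $y_{i+1}=-my_i$ for all $i$, so all $y_i$ vanish. If $x_{i+1}\neq 0$ for some $i$, then $x_i=0$ and thus $\partial_iH=x_{i+1}^m\neq 0$, a contradiction.
\end{proof}

\begin{definition}
\label{def:lt}
The \emph{top variable} of a Laurent monomial $\mu\neq 1$ in $v_0,\ldots,v_n$ is the variable of largest index that occurs in $\mu$. We order Laurent monomials lexicographically, so that $\mu>1$ if and only if its top variable has a positive exponent.

Let $g\in k[v_0,\ldots,v_n]$ be nonzero and $0\leq c\leq n$. We regard $g$ as a polynomial in $v_c,\ldots,v_n$ with coefficients in $k[v_0,\ldots,v_{c-1}]$, and denote by $\lt_c(g)$ its term with the largest monomial, including the coefficient. The map $\lt_c$ is multiplicative, and $\lt:=\lt_0$ is the usual \emph{leading term}.

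Nonzero elements $g_1,\ldots,g_q$ of an extension field of $k$ are \emph{projectively independent} if they are not a zero of any nonzero homogeneous polynomial over $k$. Equivalently, the ratios $g_1/g_2,\ldots,g_{q-1}/g_q$ are algebraically independent over $k$.
\END
\end{definition}

We recall a standard property of leading terms.

\begin{lemma}
\label{lem:lt}
Let $g_1,\ldots,g_q\in k[v_0,\ldots,v_n]$ be nonzero. If $\lt_c(g_1),\ldots,\lt_c(g_q)$ are projectively independent for some $c$, then so are $g_1,\ldots,g_q$.
\end{lemma}

\begin{proof}
Let $P$ be a nonzero homogeneous polynomial. Evaluated at the $\lt_c(g_i)$, each term of $P$ becomes a monomial in $v_c,\ldots,v_n$ times a coefficient. Let $\mu$ be the largest of these monomials, and let $P_0$ be the sum of the terms of $P$ that give $\mu$. The term of $P(g_1,\ldots,g_q)$ with monomial $\mu$ is $P_0(\lt_c(g_1),\ldots,\lt_c(g_q))$, which is nonzero by assumption.
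\end{proof}

\section{A linear system for highly tangent lines}

The aim of this section is Proposition~\ref{prp:y}, which provides a large family of lines on which $\Phi$ restricts to a polynomial of degree at most one.

\begin{notation}
\label{ntn:E}
Let $t,v_1,\ldots,v_n$ be indeterminates. We set $\ell_0:=1$, and for $1\leq i\leq n$ we set
\[
\ell_i:=1+v_it,\qquad f_i:=\ell_{i-1}\ell_i^m=\sum_{j=0}^dE_{j,i}\,t^j.
\]
The restriction of $\Phi$ to a line $x_i=z_i\ell_i(t)$ is then $\sum_i z_{i-1}z_i^m f_i(t)$. The matrix $E=(E_{j,i})$ has rows $0\leq j\leq d$, columns $1\leq i\leq n$ and entries
\[
E_{j,1}=\binom mj v_1^j,\qquad
E_{j,i}=\binom mj v_i^j+\binom m{j-1}v_{i-1}v_i^{j-1}\quad(i\geq 2).
\]
Row $j$ has \emph{type 1} if $\binom mj\neq 0$, and \emph{type 2} if $\binom mj=0\neq\binom m{j-1}$. All other rows are zero. We put
\[
\mu(j,i):=\begin{cases}v_i^j&\text{if row $j$ has type 1,}\\ v_{i-1}v_i^{j-1}&\text{if row $j$ has type 2.}\end{cases}
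\]
In a nonzero row, the entry $E_{j,i}$ has leading monomial $\mu(j,i)$, with one exception: $E_{j,1}=0$ if row $j$ has type~2. The auxiliary variable $v_0$ occurs only in the monomials $\mu(j,1)$ of these zero entries.

Let $j_1<\cdots<j_r$ be the indices $j\geq 2$ of the nonzero rows. They include $m$ and $d$, so
\[
2\leq r\leq d-1\leq n-1.
\]
Let $M$ be the $r\times n$ matrix formed by these rows. For $1\leq a\leq r+1$, let $\Delta_a$ be the minor of $M$ on the columns $\{1,\ldots,r+1\}\setminus\{a\}$.
\END
\end{notation}

In characteristic zero we have $r=d-1$, and only row $d$ has type~2. Lemma~\ref{lem:diag}c and Case~2 in the proof of Proposition~\ref{prp:minors} are needed only in positive characteristic.

\begin{example}
\label{exm:minors}
Suppose that $k=\Q$ and $n=d=5$. The first column of $M$ and its $i$-th column for $2\leq i\leq 5$ are
\[
\begin{bmatrix}6v_1^2\\4v_1^3\\v_1^4\\0\end{bmatrix}
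\qquad\text{and}\qquad
\begin{bmatrix}6v_i^2+4v_{i-1}v_i\\4v_i^3+6v_{i-1}v_i^2\\v_i^4+4v_{i-1}v_i^3\\v_{i-1}v_i^4\end{bmatrix}.
\]
By the next lemma, the leading monomials of $\Delta_1,\ldots,\Delta_5$ are
\[
v_2^2v_3^3v_4^5v_5^4,\quad v_1^2v_3^3v_4^5v_5^4,\quad v_1^2v_2^3v_4^5v_5^4,\quad v_1^2v_2^3v_3^4v_4v_5^4,\quad v_1^2v_2^3v_3^5v_4^4.
\]
Their consecutive ratios have top variables $v_2$, $v_3$, $v_4$ and $v_5$, and are therefore algebraically independent.
\END
\end{example}

\begin{lemma}
\label{lem:diag}
Let $D$ be the minor of $E$ on nonzero rows $h_1<\cdots<h_q$ and columns $i_1<\cdots<i_q$.
\begin{parts}
\item For any nonzero rows $j<j'$ and any columns $i<i'$ we have
\[
Q:=\frac{\mu(j,i)\,\mu(j',i')}{\mu(j',i)\,\mu(j,i')}>1.
\]
The top variable of $Q$ is $v_{i'}$ or $v_{i'-1}$, and it is $v_{i'}$ if row $j'$ has type~1.
\item No monomial of $D$ is larger than $\prod_a\mu(h_a,i_a)$. If row $h_1$ has type~1, then this product is the leading monomial of $D$, and in particular $D\neq 0$.
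\item Suppose that $q\geq 3$, that row $h_3$ has type~1, and that the minor $\delta$ on rows $h_1,h_2$ and columns $i_1,i_2$ is nonzero. Then $D\neq 0$, and for $c:=i_3$ we have
\[
\lt_c(D)=\delta\prod_{a\geq 3}\lt(E_{h_a,i_a}).
\]
\end{parts}
\end{lemma}

\begin{proof}
a) We have $\mu(j',i)/\mu(j,i)=v_i^\alpha v_{i-1}^\beta$, where $\alpha\geq 0$ and $\beta$ do not depend on $i$. If $\alpha>0$, then $Q$ has top variable $v_{i'}$ with exponent $\alpha$. If $\alpha=0$, then $j'=j+1$, row $j$ has type~1 and row $j'$ has type~2. In this case $\beta=1$ and $Q=v_{i'-1}/v_{i-1}$.

b) In the Leibniz expansion of $D$, the summand $\pm\prod_aE_{h_{\sigma(a)},i_a}$ of a permutation $\sigma$ is either zero or has leading monomial
\[
\mu_\sigma:=\prod_a\mu(h_{\sigma(a)},i_a).
\]
If $a<b$ and $\sigma(a)>\sigma(b)$, then exchanging these two values multiplies $\mu_\sigma$ by a monomial $Q>1$ as in a). Every permutation can be turned into the identity by such exchanges, so $\mu_\sigma<\mu_{\mathrm{id}}$ for $\sigma\neq\mathrm{id}$. If row $h_1$ has type~1, then no diagonal entry is zero, so the summand of the identity is nonzero.

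c) The permutations that fix all $a\geq 3$ together contribute $\delta\prod_{a\geq3}E_{h_a,i_a}$. The factor $\delta$ involves only $v_1,\ldots,v_{c-1}$, the factors with $a\geq 4$ involve only $v_c,\ldots,v_n$, and row $h_3$ has type~1. Thus $\lt_c$ of this contribution is the asserted expression. Its monomial is the part of $\mu_{\mathrm{id}}$ in $v_c,\ldots,v_n$.

Let $\sigma$ be any other permutation, and let $b\geq 3$ be the largest index that it moves. We sort $\sigma$ as in b), starting with the exchange at the positions $\sigma^{-1}(b)<b$. By a), the top variable of the first factor $Q$ has index $c$ if $b=3$, and index at least $i_b-1\geq c$ if $b\geq 4$. All factors are larger than $1$, so $\mu_{\mathrm{id}}/\mu_\sigma>1$ has a top variable of index at least $c$. Hence the part of $\mu_\sigma$ in $v_c,\ldots,v_n$ is strictly smaller than that of $\mu_{\mathrm{id}}$, and $\sigma$ does not contribute to $\lt_c(D)$.
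\end{proof}

\begin{proposition}
\label{prp:minors}
The minors $\Delta_1,\ldots,\Delta_{r+1}$ are nonzero and projectively independent.
\end{proposition}

\begin{proof}
For $1\leq a\leq r$ we put $\rho_a:=\mu(j_a,a+1)/\mu(j_a,a)$. Since $j_a\geq 2$, the top variable of $\rho_a$ is $v_{a+1}$. Thus $\rho_a$ lies in $k(v_0,\ldots,v_{a+1})$ and is transcendental over $k(v_0,\ldots,v_a)$. The diagonals of the matrices defining $\Delta_a$ and $\Delta_{a+1}$ differ only in row $j_a$, where their entries are $E_{j_a,a+1}$ and $E_{j_a,a}$, respectively.

\smallskip
\emph{Case 1: row $j_1$ has type 1.}
By Lemma~\ref{lem:diag}b the minors are nonzero and $\lt(\Delta_a)/\lt(\Delta_{a+1})\in k^*\rho_a$. These ratios are algebraically independent, so Lemma~\ref{lem:lt} applies.

\smallskip
\emph{Case 2: row $j_1$ has type 2.}
Row $j_1-1$ then has type~1, so $j_1=2$ by minimality. Thus $m\neq 0$ and $\binom m2=0$ in $k$. From $m(m-1)=2\binom m2$ we see that $k$ has characteristic $p>0$ and that $p$ divides $m-1$. Hence $(1+t)^{m-1}$ is a nonconstant polynomial in $t^p$. If $\gamma t^e$ is its lowest nonconstant term, then
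\[
(1+t)^m=1+t+\gamma t^e+\gamma t^{e+1}+(\text{higher terms}),
\]
and $e\geq 3$ because $\binom m2=0$. It follows that $r\geq 3$, that $(j_1,j_2,j_3)=(2,e,e+1)$, and that row $j_3$ has type~1. The upper left $2\times3$ block of $M$ is
\[
\begin{bmatrix}0&v_1v_2&v_2v_3\\ \gamma v_1^e&\gamma v_2^e&\gamma v_3^e\end{bmatrix}.
\]
Let $\delta_a$ be the minor of this block that omits column $a$, so that
\[
\delta_1=\gamma v_2v_3(v_1v_3^{e-1}-v_2^e),\qquad
\delta_2=-\gamma v_1^ev_2v_3,\qquad
\delta_3=-\gamma v_1^{e+1}v_2.
\]
By Lemma~\ref{lem:diag}c all $\Delta_a$ are nonzero, and
\begin{align*}
\lt_4(\Delta_a)&=\delta_a\prod_{b\geq 3}\lt(E_{j_b,b+1})&&\text{if } a\leq 3,\\
\lt_3(\Delta_a)&=\delta_3\prod_{3\leq b<a}\lt(E_{j_b,b})\prod_{b\geq a}\lt(E_{j_b,b+1})&&\text{if } a\geq 4.
\end{align*}
Put $\theta_a:=\lt_4(\Delta_a)/\lt_4(\Delta_{a+1})$. The first two ratios,
\[
\theta_1=(v_2/v_1)^e-(v_3/v_1)^{e-1}\qquad\text{and}\qquad\theta_2=v_3/v_1,
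\]
are algebraically independent elements of $k(v_1,v_2,v_3)$. Since the order is lexicographic, $\lt_3(\Delta_a)$ and $\lt_4(\Delta_a)$ have the same exponents of $v_4,\ldots,v_n$. Therefore $\theta_a\in k(v_1,v_2,v_3)^*\rho_a$ for $a\geq 3$. Thus $\theta_1,\ldots,\theta_r$ are algebraically independent, and Lemma~\ref{lem:lt} applies with $c=4$.
\end{proof}

\begin{proposition}
\label{prp:y}
Let $\Lambda:=k(v_1,\ldots,v_n,w_{r+1},\ldots,w_n)$, where the $w_i$ are new indeterminates. There exist $y_1,\ldots,y_n\in\Lambda$ with the following properties.
\begin{parts}
\item The polynomial $g:=y_1f_1+\cdots+y_nf_n\in\Lambda[t]$ has degree at most one.
\item The elements $y_1,\ldots,y_n$ are algebraically independent over $k$.
\item The polynomials $g$ and $\ell_n$ are linearly independent over $\Lambda$. If $m\neq 0$ in $k$, then so are $g$ and $\ell_0$.
\end{parts}
\end{proposition}

\begin{proof}
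Write $k(v):=k(v_1,\ldots,v_n)$. Since $\Delta_{r+1}\neq 0$, the first $r$ columns of $M$ are linearly independent over $k(v)$. The kernel of $M$ therefore has a basis $\eta_{r+1},\ldots,\eta_n\in k(v)^n$, where
\[
\eta_{r+1}:=(\Delta_1,-\Delta_2,\ldots,(-1)^r\Delta_{r+1},0,\ldots,0),
\]
and where for $i>r+1$ the last $n-r$ coordinates of $\eta_i$ are those of the $i$-th unit vector. We define
\[
(y_1,\ldots,y_n):=w_{r+1}\eta_{r+1}+\cdots+w_n\eta_n.
\]

a) This restates that $My=0$, since the rows $j\geq 2$ of $E$ that are not in $M$ are zero.

b) Let $y^\circ\in\Lambda^{r+1}$ consist of the first $r+1$ coordinates of $w_{r+1}\eta_{r+1}$. These are algebraically independent over $k$. Indeed, comparing powers of $w_{r+1}$ reduces any relation to a homogeneous one, which is excluded by Proposition~\ref{prp:minors}. This proves b) if $n=r+1$.

In general, put $w':=(w_{r+2},\ldots,w_n)$. We have $(y_{r+2},\ldots,y_n)=w'$, and $(y_1,\ldots,y_{r+1})-y^\circ$ is a vector of linear forms in $w'$. We write a nonzero $P\in k[Y_1,\ldots,Y_n]$ in multi-index notation as
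\[
P=\sum_\alpha P_\alpha(Y_1,\ldots,Y_{r+1})\,(Y_{r+2},\ldots,Y_n)^\alpha,
\]
and choose $\alpha$ of minimal total degree with $P_\alpha\neq 0$. Then $P(y)$ is a polynomial in $w'$ in which $(w')^\alpha$ has coefficient $P_\alpha(y^\circ)\neq 0$.

c) Let $R_0$ and $R_1$ be rows $0$ and $1$ of $E$, so that $g=R_0y+(R_1y)\,t$. We need to show that $(R_1-v_nR_0)y\neq 0$, and that $R_1y\neq 0$ if $m\neq 0$. As the $w_i$ are indeterminates, a row vector $R\in k(v)^n$ satisfies $Ry=0$ only if it annihilates the kernel of $M$, that is, only if it lies in the row space of $M$.

For $h\in\{0,1\}$, let $D_h$ be the minor of $E$ on rows $h,j_1,\ldots,j_r$ and columns $1,\ldots,r+1$. It suffices to show that $D_1-v_nD_0\neq 0$, and that $D_1\neq 0$ if $m\neq 0$. Row $0$ has type~1. Row $1$ has type~1 if $m\neq 0$, and type~2 otherwise. By Lemma~\ref{lem:diag}b, the leading monomial of $D_0$ is $\Pi:=\prod_a\mu(j_a,a+1)$, and every monomial of $D_1$ is at most
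\[
\mu(1,1)\,\Pi\leq v_1\Pi<v_n\Pi.
\]
Hence $D_1-v_nD_0\neq 0$. If $m\neq 0$, then the same lemma gives $D_1\neq 0$.
\end{proof}

\section{Parametrization by residual points}

We now construct the lines and deduce the statements of the introduction. The quintic fourfold serves as an illustration of the general formula.

\begin{example}
\label{exm:quintic}
We continue Example~\ref{exm:minors} and consider
\[
C_{5,5}\colon\quad x_0^5+x_0x_1^4+x_1x_2^4+x_2x_3^4+x_3x_4^4+x_4x_5^4=0.
\]
For parameters $v_1,\ldots,v_5,w,z$ and $1\leq i\leq 5$ we put
\[
y_i:=(-1)^{i-1}w\Delta_i,\qquad z_5:=z,\qquad z_{i-1}:=y_i/z_i^4.
\]
On the line $x_i=z_i\ell_i(t)$ the equation of $C_{5,5}$ is linear in $t$, with root
\[
\tau=-\frac{z_0^5+y_1+\cdots+y_5}{4v_1y_1+\sum_{i=2}^5(v_{i-1}+4v_i)y_i}.
\]
The proof below shows that the resulting map
\[
(v_1,\ldots,v_5,w,z)\mapsto\bigl(z_0:z_1(1+v_1\tau):\cdots:z_5(1+v_5\tau)\bigr)
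\]
dominates $C_{5,5}$. For instance, at $v=(1,-1,1,2,-1)$ the kernel of $M$ is spanned by $(-39,-26,72,5,9)$, and the linearity in $t$ is the identity
\begin{multline*}
-39(1+t)^4-26(1+t)(1-t)^4+72(1-t)(1+t)^4\\
+5(1+t)(1+2t)^4+9(1+2t)(1-t)^4=21+165\,t.
\end{multline*}
Varying $z$ alone then traces a rational curve on $C_{5,5}$.
\END
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
The hypersurface $X\subset\PP^n$ defined by $F$ is geometrically integral by Lemma~\ref{lem:smooth}a. Let $\Lambda$, $y_i$ and $g$ be as in Proposition~\ref{prp:y}, and let $z$ be a further indeterminate. The $y_i$ are nonzero, so we can define $z_n,\ldots,z_0\in\Lambda(z)^*$ by
\[
z_n:=z,\qquad z_{i-1}:=y_i/z_i^m\quad(1\leq i\leq n).
\]
By descending induction, $z_i\in\Lambda^*z^{(-m)^{n-i}}$. Thus for $0\leq i\leq n$ we have
\[
z_0^mz_i=\kappa_iz^{\varepsilon_i},\qquad\text{where }\kappa_i\in\Lambda^*\text{ and }\varepsilon_i:=(-m)^{n-i}-(-m)^{n+1}.
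\]
Since $m\geq 2$, the integers $0,\varepsilon_0,\ldots,\varepsilon_n$ are pairwise distinct.

Consider the line $\xi(t):=(z_0\ell_0(t),\ldots,z_n\ell_n(t))$. The monomial $x_{i-1}x_i^m$ takes the value $y_if_i(t)$ at $\xi(t)$. Hence, by Proposition~\ref{prp:y}a,
\begin{equation}
\label{eq:line}
F(\xi(t))=g(t)+\sum_{i=0}^n\lambda_i\kappa_iz^{\varepsilon_i}\ell_i(t)=U+Vt
\end{equation}
for some $U,V\in\Lambda[z,z^{-1}]$.

\smallskip
\emph{Claim 1: We have $V\neq 0$, and $\tau:=-U/V$ is transcendental over $\Lambda$.}

Suppose that $U$ and $V$ are linearly dependent over $\Lambda$. The coefficients of the powers of $z$ in \eqref{eq:line} are then all $\Lambda$-multiples of a single polynomial in $t$. These coefficients include $g$, $\lambda_0\kappa_0\ell_0$ and $\lambda_n\kappa_n\ell_n$. Since $\lambda_n\neq 0$ or $m\lambda_0\neq 0$, this contradicts Proposition~\ref{prp:y}c. Therefore $V\neq0$ and $\tau$ is a nonconstant element of $\Lambda(z)$, which proves the claim.

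\smallskip
We have $F(\xi(\tau))=0$, and the first coordinate $z_0$ of $\xi(\tau)$ is nonzero. As $\Lambda(z)$ is purely transcendental over $k$, the point $\xi(\tau)$ defines a rational map $\varphi$ over $k$ from an affine space to $X$.

\smallskip
\emph{Claim 2: The elements $y_1f_1(\tau),\ldots,y_nf_n(\tau)$ are algebraically independent over $k$.}

Suppose that they are a zero of a polynomial $P$ over $k$. By Claim~1, the identity $P(y_1f_1(t),\ldots,y_nf_n(t))=0$ holds in $\Lambda[t]$. Setting $t=0$ gives $P(y_1,\ldots,y_n)=0$, because $f_i(0)=1$. Thus $P=0$ by Proposition~\ref{prp:y}b.

\smallskip
By Claim~2, the $n-1$ rational functions $x_{i-1}x_i^m/(x_0x_1^m)$ with $2\leq i\leq n$ are defined at $\xi(\tau)$ and take algebraically independent values there. The closure of the image of $\varphi$ therefore has dimension at least $n-1$. Since $X$ is integral of dimension $n-1$, the map $\varphi$ is dominant.
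\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
If $m\neq 0$ in $k$, then $C_{d,n}$ is smooth by Lemma~\ref{lem:smooth}b, and it is unirational by Theorem~\ref{thm:family} with $\lambda=(1,0,\ldots,0)$. If $m=0$ in $k$, then $K_{d,n}$ is smooth by Lemma~\ref{lem:smooth}c, and it is unirational by Theorem~\ref{thm:family} with $\lambda=(0,\ldots,0,1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
For $d\leq n$ we apply Theorem~\ref{thm:exist}. If $X\subset\PP^n$ is smooth of degree $d>n$, then $\omega_X\cong\mathcal O_X(d-n-1)$ has a nonzero section. In characteristic zero, its pullback along a dominant map $\PP^{n-1}\dashrightarrow X$ would be a nonzero regular $(n-1)$-form on $\PP^{n-1}$, and no such form exists.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
Over $\Q$, both hypersurfaces are smooth by Lemma~\ref{lem:smooth} and unirational by Theorem~\ref{thm:family}. The images of the $\Q$-points of $\PP^{n-1}$ are then Zariski dense. Superrigidity is Theorem~\ref{thm:rigid}.
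\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:section}]
Let $Y\subset\PP^N$ be the given hypersurface. Since $k$ is infinite, Bertini's theorem provides coordinates $x_0,u_1,\ldots,u_N$ such that the hyperplane $x_0=0$ is transversal to $Y$. Let $G(x_0,u)$ be the equation of $Y$, and define $X\subset\PP^{N+d}$ by
\[
G(x_0,u)+x_0x_1^m+x_1x_2^m+\cdots+x_{d-1}x_d^m=0.
\]
Then $Y$ is the section $x_1=\cdots=x_d=0$ of $X$. By Lemma~\ref{lem:smooth}b with $n=d$, the hypersurface $X$ is smooth, and hence integral.

In the chart $x_0=1$ we project $X$ to the coordinates $u$. The generic fibre is the affine part of the hypersurface in Theorem~\ref{thm:family} over the field $k(u)$, with $n=d$ and $\lambda=(G(1,u),0,\ldots,0)$. As $m\,G(1,u)\neq 0$, this fibre is unirational over $k(u)$. Its function field is $k(X)$. Thus $k(X)$ is contained in a finitely generated purely transcendental extension of $k(u)$, and therefore of $k$.
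\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:family} uses the hypothesis $n\geq d$ only through the inequality $n\geq r+1$. In characteristic $p>0$ the number $r$ can be smaller than $d-1$, and the parametrization need not be separable. For example, if $d-1$ is a power of $p$, then $r=2$, so $K_{d,n}$ is smooth and unirational for all $n\geq 3$. This agrees with Shioda's unirational Fermat surfaces of degree $p+1$ \cite[1974]{shioda1}, which already show that Corollary~\ref{cor:iff} requires characteristic zero.
\END
\end{remark}

\end{document}
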